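\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title{Desingularization of Poisson Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex Poisson variety, of any dimension and with arbitrary singularities, is the image of a projective birational Poisson morphism from a variety with terminal singularities. In general no further improvement is possible. We also give an embedded version for Poisson hypersurfaces, and a local description of the singularities that remain in dimension three. These results rest on a lower bound for the filtration degree of a polyvector field along an arbitrary divisor, in terms of log discrepancies on a relative minimal model.
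\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Blowing up is the standard way of simplifying a singular space, and one would like it to respect whatever geometric structure the space carries. For vector fields there is no difficulty, since they lift to any functorial resolution. Poisson structures, on the other hand, tend to acquire poles. Polishchuk \cite{pol} determined the smooth centers along which a Poisson manifold can be blown up. In the theory of weightings of Loizides--Meinrenken \cite{lm}, the lifting of a tensor field to a weighted blow-up is governed by its \emph{filtration degree}. Since weighted blow-ups resolve the singularities of all varieties \cite{atw,mcq}, one is led to ask how far the singularities of a Poisson variety can be improved by birational \emph{Poisson} morphisms.

As an example, give $\C^3=\mathfrak{sl}_2^*$ its linear Poisson structure, with Casimir function $c=xy+z^2$, and let $w$ be an additional Casimir variable. The Poisson threefold $c=w^3$ has an isolated singularity, but it admits no non-trivial Poisson modification at all. The Poisson hypersurface $c^2=w^3$ in $\C^4$ has cusps along a surface through the origin, but no weighted blow-up with center through the origin is Poisson. Thus some singularities have to remain, and weighted blow-ups of smooth spaces will not remove all the others.

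The closest earlier result is due to Lapointe, Matviichuk, Pym and Zupancic \cite{lmpz}. They treat Poisson subvarieties of smooth Poisson threefolds, and reduce their singularities, by a functorial sequence of weighted blow-ups, to Du Val points of surfaces and to certain singularities of plane curves. Our main result, Theorem \ref{th:main}, answers the question for Poisson varieties of every dimension:
\begin{quote}
\emph{For every Poisson variety $Y$ there is a projective birational Poisson morphism $X\to Y$, which is an isomorphism over the smooth locus of $Y$, such that $X$ has $\Q$-factorial terminal singularities.}
\end{quote}
In particular, $X$ has rational singularities and is smooth in codimension two. No assumption is made on the singularities of $Y$ or on the rank of the bracket. In fact \emph{any} relative minimal model of $Y$ will do, and all polyvector fields on $Y$ lift to it at once. The threefold above is terminal, so the conclusion cannot be strengthened to smoothness, even in the orbifold sense.

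There is also an embedded version. Theorem \ref{th:embedded} says that a Poisson hypersurface in a normal Poisson variety acquires canonical singularities after a functorial Poisson modification of the ambient space. Canonical surface singularities are the Du Val points, so this is the counterpart, in all dimensions, of the reduction of surfaces in \cite{lmpz}. Unlike in \cite{lmpz}, the ambient space need not remain a smooth orbifold. For Poisson threefolds we go beyond terminal models, using further weighted blow-ups. The singular points that remain are those at which the $1$-form defining the bracket does not vanish (Theorem \ref{th:threefolds}).

All of this follows from one inequality. Let $\pi\colon X\to Y$ be a projective birational morphism, and $(X,\Delta)$ a log canonical pair such that $K_X+\Delta$ is nef over $Y$. Theorem \ref{th:estimate} states that for every polyvector field $\sigma$ on $Y$ tangent to $\pi_*\Delta$, and every divisor $E$ over $Y$, the filtration degree of $\sigma$ along $E$ satisfies
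\[ \deg_E\sigma\ \ge\ -A_{X,\Delta}(E),\]
where $A_{X,\Delta}$ is the log discrepancy. The point is that the right hand side is computed on $X$, while $\sigma$ is only known to be regular on $Y$. A related argument applies to arbitrary contravariant tensor fields and multidifferential operators. It shows, for instance, that differential star products on a $\Q$-Gorenstein variety lift to a model with log terminal singularities (Section \ref{sec:general}).

Some special cases of the lifting property were known. It is classical for the minimal resolution of a surface, and for vector fields it follows from equivariance. Crepant resolutions were treated by Namikawa \cite{nam} in the symplectic case and by Fu \cite{fu}. For cones over projective manifolds it amounts to vanishing theorems of Akizuki--Nakano and Wahl \cite{wahl}. Our proof borrows from the extension theory of differential forms \cite{gkkp,graf,gk} the idea of applying the Bogomolov--Sommese theorem on a well-chosen exceptional divisor. That theory concerns covariant tensors on log canonical spaces, whereas here $Y$ is arbitrary and the tensors are contravariant. The existence of the models themselves is a result of the minimal model program \cite{bchm}.

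\section{Filtration degrees}
\subsection{Definitions}
Varieties are irreducible and quasi-projective over $\C$. A \emph{divisor over $Y$} is a prime divisor $E$ on a normal variety $W$ with a birational morphism $W\to Y$. It is \emph{exceptional} if its image in $Y$ has codimension at least two. Near a general point of $E$, choose coordinates $\tau,y_2,\ldots,y_n$ with $E=\{\tau=0\}$. The vector fields $\tau\p_\tau,\p_{y_2},\ldots,\p_{y_n}$ are a frame for the logarithmic tangent bundle $T_W(-\log E)$.

\begin{definition}
The \emph{filtration degree} $\deg_E\sigma$ of a rational tensor field $\sigma$ is the least order along $E$ of its coefficients in this frame and its dual. We call $\sigma$ \emph{logarithmic along $E$} if $\deg_E\sigma\ge0$.
\end{definition}

The forms $df/f$, for non-zero rational functions $f$, generate $\Omega^1_W(\log E)$ at the generic point of $E$. Hence, for a $p$-vector field,
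\begin{equation}\label{eq:degree}
\deg_E\sigma=\min_{f_1,\ldots,f_p}\Big(\ord_E\sigma(df_1,\ldots,df_p)-\sum_i\ord_E f_i\Big).
\end{equation}
In particular, the degree depends only on the valuation $\ord_E$. If $E$ is the exceptional divisor of a weighted blow-up, it is the filtration degree for the weighting, as in \cite{lm}. Under a finite cover, logarithmic frames pull back to logarithmic frames, so degrees are multiplied by the ramification index.

A \emph{polyvector field} on a normal variety $Y$ is a rational polyvector field that is regular along every prime divisor of $Y$. By normality, this is the same as a skew-symmetric multiderivation of $\O_Y$. A polyvector field that is logarithmic along $E$ is regular along $E$. A \emph{Poisson variety} is a variety with a Poisson bracket on its structure sheaf; the corresponding bivector field is denoted $\sigma$.

\begin{definition}
A \emph{Poisson modification} of a Poisson variety $Y$ is a projective birational morphism $X\to Y$, with $X$ normal, such that $\sigma$ is regular along every prime divisor of $X$.
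\end{definition}

In this case $X$ is a Poisson variety, and $X\to Y$ is a Poisson morphism. By a theorem of Kaledin \cite{kal}, the normalization of $Y$ is a Poisson modification.

\begin{lemma}\label{lem:casimir}
Suppose the Poisson structure $\sigma$ is regular along $E$. Then it is logarithmic along $E$ if and only if $E$ is a Poisson hypersurface. This is the case if some non-zero Casimir function vanishes along $E$.
\end{lemma}
\begin{proof}
Both conditions say that $\iota_{d\tau}\sigma$ is divisible by $\tau$. If $u\tau^b$ is a Casimir function, with $u$ a unit and $b>0$, then $b\,\iota_{d\tau}\sigma=-\tau u^{-1}\iota_{du}\sigma$.
\end{proof}

\subsection{Examples}
Let $M=\C^4$, with coordinates $x,y,z,w$, where $w$ is a Casimir function and
\[ \{z,x\}=x,\qquad \{z,y\}=-y,\qquad \{x,y\}=2z.\]
Put $c=xy+z^2$. The functions $c,w$ are Casimir functions, and the symplectic leaves outside the $w$-axis have dimension two.

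\begin{example}\label{ex:rigid}
The threefold $Y=\{c=w^3\}$ has no Poisson modification other than the identity. The image of the exceptional locus of such a modification has dimension at most one and is invariant under Hamiltonian flows. So it can only be the origin. Since $Y$ is factorial, there would then be an exceptional divisor $E$ over the origin. The Casimir function $w$ vanishes along $E$, so $\deg_E\sigma\ge0$ by Lemma \ref{lem:casimir}. Now \eqref{eq:degree} gives
\[ \ord_Ex=\ord_E\{z,x\}\ge\ord_Ez+\ord_Ex,\]
contradicting $\ord_Ez>0$. The same argument applies in orbifold charts. As $Y$ is not a quotient singularity, it has no Poisson resolution by an orbifold either.
\end{example}

\begin{example}\label{ex:weighted}
No weighted blow-up of $M$ is Poisson if its center $N$ contains the origin and has codimension at least two. Otherwise $N$ would be invariant under $\operatorname{SL}_2$, and $T_0N$ would be a subrepresentation of $\mathfrak{sl}_2\oplus\C$ of dimension at most two. Hence $N$ would lie in the $w$-axis. Then $x,y,z$ and the Casimir function $c$ would vanish along the exceptional divisor, giving the same contradiction as before. So such blow-ups cannot remove the cusps of the Poisson hypersurface $\{c^2=w^3\}$ near the origin.
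\end{example}

\section{Lifting to minimal models}
\subsection{Models}\label{subsec:models}
We use the terminology of \cite{km,kol}. Let $X$ be normal, and $\Delta$ a reduced divisor such that $K_X+\Delta$ is $\Q$-Cartier. For a birational morphism $\mu\colon W\to X$, the \emph{log discrepancies} $A(E)=A_{X,\Delta}(E)$ of the prime divisors of $W$ are defined by
\[ K_W=\mu^*(K_X+\Delta)+\sum_E\big(A(E)-1\big)E.\]
Thus $A(E)=0$ for components of $\Delta$, and $A(E)=1$ for the other prime divisors of $X$. The pair is \emph{log canonical} if $A\ge0$, and \emph{canonical} if $A\ge1$ on divisors exceptional over $X$. For $\Delta=0$, one calls $X$ \emph{klt} if $A>0$, and \emph{terminal} if $A>1$ on exceptional divisors.

Let $Y$ be a normal variety and $D$ a reduced divisor on $Y$. The following projective birational morphisms $\pi\colon X\to Y$ exist, by \cite{bchm} and \cite{ox}; see \cite[Section 1.4]{kol}.
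\begin{enumerate}
\item A \emph{terminal model} of $Y$: here $X$ is $\Q$-factorial and terminal, and $K_X$ is $\pi$-nef. It is an isomorphism over the smooth locus of $Y$.
\item The \emph{canonical model} of $(Y,D)$: here $\Delta$ is the strict transform of $D$, the pair $(X,\Delta)$ is canonical, and $K_X+\Delta$ is $\pi$-ample. It is unique, commutes with smooth base change, and is an isomorphism where $Y$ and $D$ are smooth.
\item A \emph{dlt model} of $(Y,D)$, provided $K_Y+D$ is $\Q$-Cartier: here $X$ is $\Q$-factorial, $\Delta$ is the strict transform of $D$ plus all exceptional divisors, $(X,\Delta)$ is divisorially log terminal (dlt), and $K_X+\Delta$ is $\pi$-nef. In particular $X$ is klt.
\end{enumerate}

By a \emph{general fiber} of an exceptional divisor $E$ over $Y$, we mean an irreducible component of a general fiber of the map from $E$ to its image. The following form of the negativity lemma is essentially due to Graf \cite{graf}.

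\begin{lemma}\label{lem:negativity}
Let $\varpi\colon W\to Y$ be a projective birational morphism of normal varieties, with $Y$ affine. Let $N$ be a $\Q$-Cartier divisor on $W$ such that $\varpi_*N$ is effective but $N$ is not. Then there is an exceptional divisor $E$, with negative coefficient in $N$, such that $N$ is big on the general fiber of $E$.
\end{lemma}
\begin{proof}
Let $L$ be $\varpi$-ample. The sheaf $\varpi_*\O(-L)$ is non-zero, so it has a section vanishing along all exceptional divisors. Its divisor $H$ is effective and contains these divisors, and $-H$ is $\varpi$-ample. Let $\lambda>0$ be minimal with $N+\lambda H\ge0$. Some prime divisor $E$ with negative coefficient in $N$ does not occur in $N+\lambda H$. On its general fiber, $N=-\lambda H+(N+\lambda H)$ is ample plus effective.
\end{proof}

\subsection{The degree estimate}
We can now state the inequality from the introduction.

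\begin{theorem}\label{th:estimate}
Let $\pi\colon X\to Y$ be a projective birational morphism of normal varieties. Let $\Delta$ be a reduced divisor such that $(X,\Delta)$ is log canonical and $K_X+\Delta$ is $\pi$-nef. Let $\sigma$ be a $p$-vector field on $Y$ that is logarithmic along the components of $D=\pi_*\Delta$.
\begin{enumerate}
\item[(a)] Every divisor $E$ over $Y$ satisfies $\deg_E\sigma\ge-A_{X,\Delta}(E)$.
\item[(b)] If $K_X+\Delta$ is $\pi$-ample, then $\deg_E\sigma\ge0$ for every $\pi$-exceptional prime divisor $E\subset X$.
\end{enumerate}
\end{theorem}

The proof occupies Section \ref{sec:proof}.

\begin{remark}
The bound in (a) is attained. Take $X=Y=\C^n$, $\Delta=0$, and positive weights $w_1,\ldots,w_p$ for the first $p$ coordinates. The exceptional divisor of the weighted blow-up has $A(E)=\sum w_i$, and $\p_{x_1}\wedge\cdots\wedge\p_{x_p}$ has degree $-\sum w_i$.

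One cannot replace $A_{X,\Delta}$ by $A_{Y,D}$, and divisors with $A_{Y,D}(E)<0$ may carry poles. For $Y=M$ and $D=\{c^2=w^5\}$, the weights $(5,5,5,4)$ give $A_{Y,D}(E)=-1$, while $\deg_E\sigma=-5$.
\end{remark}

\subsection{Lifts of polyvector fields}
\begin{theorem}\label{th:lift}
Let $Y$ be a normal variety and $D$ a reduced divisor.
\begin{enumerate}
\item[(a)] Let $(X,\Delta)$ be the canonical model, or a dlt model, of $(Y,D)$. Every polyvector field on $Y$ that is logarithmic along $D$ is regular on $X$, and is logarithmic along $\Delta$ and along all exceptional divisors.
\item[(b)] Let $\pi\colon X\to Y$ be projective and birational, with $X$ klt and $K_X$ $\pi$-nef. Every polyvector field on $Y$ is regular on $X$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), only the exceptional divisors need to be checked. Use Theorem \ref{th:estimate}(b) for the canonical model. For a dlt model use Theorem \ref{th:estimate}(a), since the exceptional divisors have $A(E)=0$.

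For (b), the base point free theorem \cite[Theorem 3.24]{km} factors $\pi$ through a birational morphism $\phi\colon X\to X^c$, where $K_X=\phi^*K_{X^c}$ and $K_{X^c}$ is ample over $Y$. Then $X^c$ is klt. By Theorem \ref{th:estimate}(b), the given polyvector field $\sigma$ is regular on $X^c$.

The remaining step is local on $X^c$. Let $r$ be the index of $K_{X^c}$, and $\omega$ a generator of $\O(rK_{X^c})$. Let $\wt X\to X^c$ be the index one cover, obtained by adjoining an $r$-th root $\vol$ of $\omega$. This cover is \'etale in codimension one, $\wt X$ is klt, and $\vol$ generates its canonical sheaf. So the form $\eta=\iota_\sigma\vol$ is regular on the smooth locus of $\wt X$. On a klt variety, every such form extends regularly to any resolution \cite[Theorem 1.4]{gkkp}.

Let $E$ be a prime divisor of $X$, and $\wt E$ a divisor over $\wt X$ lying above $E$. Since $K_X=\phi^*K_{X^c}$, the form $\omega$ has neither a zero nor a pole along $E$. Hence the cover is unramified along $E$, and $\vol$ has neither a zero nor a pole along $\wt E$. As $\eta$ is regular along $\wt E$, so is $\sigma$. Thus $\sigma$ is regular along $E$.
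\end{proof}

\section{Poisson models}
\subsection{Terminal models}
Applying Kaledin's theorem and then Theorem \ref{th:lift}(b), we obtain our main result.

\begin{theorem}[Poisson desingularization]\label{th:main}
Every Poisson variety $Y$ has a Poisson modification $X\to Y$, which is an isomorphism over the smooth locus of $Y$, such that $X$ is $\Q$-factorial and terminal. More precisely, every terminal model of the normalization of $Y$ is a Poisson modification, and so is its canonical model.
\end{theorem}

The model does not depend on the bracket. If one is content with canonical singularities, it is functorial for smooth morphisms.

\subsection{Poisson hypersurfaces}
\begin{theorem}[Embedded desingularization]\label{th:embedded}
Let $D$ be a reduced Poisson hypersurface in a normal Poisson variety $Y$.
\begin{enumerate}
\item[(a)] The canonical model $X\to Y$ of $(Y,D)$ is a Poisson modification. The strict transform of $D$ is a disjoint union of normal Poisson varieties with canonical singularities, and all exceptional divisors are Poisson hypersurfaces.
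\item[(b)] If $K_Y+D$ is $\Q$-Cartier, then every dlt model $(X,\Delta)$ of $(Y,D)$ is a Poisson modification, and $\Delta$ is a Poisson hypersurface.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:casimir}, $\sigma$ is logarithmic along $D$. So everything follows from Theorem \ref{th:lift}(a), except for the singularities of the strict transform $\Delta$ in (a). For these we recall the usual adjunction argument.

The canonical pair $(X,\Delta)$ is purely log terminal, so $\Delta$ is normal \cite[Proposition 5.51]{km}. Take a log resolution $\mu\colon W\to X$ on which the strict transform $\Delta_W$ is smooth. Then $K_W+\Delta_W=\mu^*(K_X+\Delta)+R$, with $R$ effective and exceptional. Restricting to $\Delta_W$ gives
\[ K_{\Delta_W}=\mu^*(K_\Delta+\Diff)+R|_{\Delta_W},\]
where the different $\Diff$ is effective. Pushing forward to $\Delta$ shows that $\Diff=0$. The same formula then says that $\Delta$ has canonical singularities.
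\end{proof}

\subsection{Application: Generically symplectic varieties}
Recall that a normal variety has \emph{symplectic singularities} \cite{bea} if its smooth locus carries a symplectic form that extends regularly to a resolution.

\begin{corollary}
Let $Y$ be a Poisson variety whose bracket is non-degenerate at a general point. Then there is a Poisson modification $X\to Y$ and a Poisson hypersurface $\Delta\subset X$ such that $(X,\Delta)$ is dlt and $X-\Delta$ has symplectic singularities.
\end{corollary}
\begin{proof}
By Theorem \ref{th:main}, we may assume that $Y$ is normal and $\Q$-factorial, of dimension $2m$. Let $D$ be the reduced zero divisor of $\sigma^m$. It is a Poisson hypersurface, since Hamiltonian vector fields preserve $\sigma^m$. Let $(X,\Delta)$ be as in Theorem \ref{th:embedded}(b). Then $\sigma^m$ has no zero divisor on $X-\Delta$, so the smooth locus of $X-\Delta$ is symplectic. As $X$ is klt, the symplectic form extends to a resolution by \cite[Theorem 1.4]{gkkp}.
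\end{proof}

\subsection{Further remarks}
\begin{enumerate}
\item Example \ref{ex:rigid} is one of many cases in which Theorem \ref{th:main} cannot be improved. Let $Y$ be any $\Q$-factorial terminal variety with symplectic singularities, such as the closure of the minimal nilpotent orbit of $E_8$. The top power of $\sigma$ trivializes $-K_Y$, so it has a pole along every exceptional divisor. Hence $Y$ has no non-trivial Poisson modification.
\item Theorem \ref{th:lift} does not use the Jacobi identity. It applies equally to Nambu structures, or to a Jacobi structure given by a bivector field and a vector field.
\item We do not treat embedded desingularization in higher codimension. For weighted blow-ups, it is already obstructed for curves in threefolds \cite{lmpz}.
\end{enumerate}

\section{Poisson threefolds}
Terminal threefolds have isolated singularities, which are classified \cite{reid}. Let $x\in X$ be such a point, and $r$ its index. The index one cover $\wt X$ is smooth or an isolated compound Du Val hypersurface in $\C^4$. The germ of $X$ at $x$ is $\wt X/\mu_r$, where $\mu_r$ acts freely outside the preimage $\tilde x$ of $x$.

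Let $\vol$ generate the canonical sheaf of $\wt X$. A Poisson structure on $X$ determines the $1$-form $\eta=\iota_\sigma\vol$ on $\wt X-\{\tilde x\}$. In the hypersurface case, the conormal sequence $0\to\O\to\O^4\to\Omega^1_{\wt X}\to0$ shows that $\Omega^1_{\wt X}$ has depth at least two at $\tilde x$. So in either case $\eta$ extends to a section of $\Omega^1_{\wt X}$, and with a suitable sign convention the bracket is given by
\begin{equation}\label{eq:bracket}
\{g,h\}\,\vol=\eta\wedge dg\wedge dh.
\end{equation}
We say that $\eta$ \emph{vanishes at $x$} if it lies in $\m\,\Omega^1_{\wt X}$, where $\m$ is the maximal ideal of $\tilde x$.

\begin{theorem}\label{th:threefolds}
Every Poisson threefold $Y$ has a Poisson modification $X\to Y$, which is an isomorphism over the smooth locus of $Y$, with the following property. The variety $X$ has finitely many singular points, all terminal, and at each of them the bracket has the form \eqref{eq:bracket} with a non-vanishing $1$-form $\eta$.
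\end{theorem}
\begin{proof}
By Theorem \ref{th:main}, we may start with a terminal Poisson threefold $X$. We use a theorem of Chen \cite{chen}: every terminal threefold singularity is resolved by a finite sequence of weighted blow-ups of singular points, through terminal threefolds, such that the blow-up of a point of index $r$ has a prime exceptional divisor $E$ with $A(E)=1+1/r$. These are blow-ups of ideals of finite colength, so they are algebraic.

Fix such a sequence for $X$. Suppose $\eta$ vanishes at a singular point $x$, and let $E$ be the first exceptional divisor over $x$. Let $\wt E$ be a divisor over $\wt X$ lying above $E$, with ramification index $e\le r$. Then $\deg_{\wt E}\vol=eA(E)$. For $g,h\in\m$ we have $\deg_{\wt E}(g\,dh)\ge2$, hence $\deg_{\wt E}\eta\ge2$. Therefore
\[ \deg_E\sigma=\frac1e\big(\deg_{\wt E}\eta-\deg_{\wt E}\vol\big)\ge\frac2e-1-\frac1r>-1.\]
Since the degree is an integer, it is non-negative, and the blow-up of $x$ is Poisson. Blow-ups over distinct points commute, so the new threefold is resolved by a shorter sequence of the same kind. After finitely many steps, no singular point is left at which $\eta$ vanishes.
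\end{proof}

If $\wt X$ is smooth, the condition on $\eta$ says that $X$ is locally the quotient of a regular Poisson manifold of rank two. In Example \ref{ex:rigid} we have $r=1$ and $\eta=\pm dw$.

\section{Further generalizations}\label{sec:general}
On dlt models, skew-symmetry is not needed. A \emph{multidifferential operator} on $Y$ is a multilinear map $\O_Y\times\cdots\times\O_Y\to\O_Y$ that is a differential operator in each argument. Contravariant tensor fields are examples. Such an operator extends to rational functions. It is \emph{logarithmic along $E$} if, at the generic point of $E$, it is built from $\tau\p_\tau,\p_{y_2},\ldots,\p_{y_n}$ with regular coefficients.

\begin{theorem}\label{th:operators}
Let $Y$ be normal with $K_Y$ $\Q$-Cartier, and let $(X,\Delta)$ be a dlt model of $(Y,0)$. Every multidifferential operator on $Y$ is regular on $X$ and logarithmic along $\Delta$.
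\end{theorem}

We use the generic semipositivity theorem of Campana--P\u{a}un \cite[Theorem 2.1]{cp} (see also \cite{cp2}) in place of the Bogomolov--Sommese theorem. Let $(G,B)$ be a projective log canonical pair with $K_G+B$ pseudo-effective. Let $\gamma\colon G'\to G$ be a finite Galois cover adapted to $B$, and $L$ an ample divisor on $G$. The theorem says that every subsheaf of the orbifold tangent sheaf of $(G,B)$ on $G'$ has degree $\le0$ with respect to $\gamma^*L$.

\begin{proof}
We may assume that $Y$ is affine and that the operator $P$ is non-zero. Where $(X,\Delta)$ has normal crossings, $P$ is a rational section of a vector bundle $\mathcal D$ of logarithmic operators of bounded order. This bundle has a filtration whose quotients are direct summands of tensor powers of $T_X(-\log\Delta)$. Let $Z$ be the divisor of the section $P$. It has non-negative coefficients along non-exceptional divisors, and we must show that it is effective.

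If not, Lemma \ref{lem:negativity} gives a component $E$ of $\Delta$ such that $Z$ is big on the general fiber $G$ of $E$. By adjunction, $E$ is normal and $(K_X+\Delta)|_E=K_E+\Diff$. Putting $B=\Diff|_G$, the pair $(G,B)$ is log canonical and $K_G+B$ is nef.

At a general point of a prime divisor of $E$ there are two possibilities \cite[Sections 3.3 and 4.1]{kol}. Either $(X,\Delta)$ has normal crossings, or it is locally $(\C^2/\mu_m)\times\C^{n-2}$, with $\mu_m$ acting freely outside the origin of $\C^2$ and $\Delta=E$ the image of a coordinate hyperplane. In the second case the coefficient of $\Diff$ is $1-1/m$. The bundles $T_X(-\log\Delta)$, $\mathcal D$ and $\O(Z)$ are defined in these orbifold charts. Their restrictions to $G$ therefore pull back to bundles on an adapted cover $G'$, outside a subset of codimension two.

The pullback of $T_X(-\log\Delta)$ has a filtration with three quotients: the trivial line bundle spanned by $\tau\p_\tau$, the orbifold tangent sheaf of $(G,B)$, and the trivial bundle given by the tangent space to the image of $E$ in $Y$. (Compare Section \ref{subsec:leading}.) None of these has a subsheaf of positive degree. In characteristic zero, this property is preserved by extensions, tensor products and direct summands. So it holds for the pullback of $\mathcal D$. But $P$ defines a non-zero map from the pullback of $\O(Z)$ to the pullback of $\mathcal D$, and $Z|_G$ has positive degree since it is big. This is a contradiction.
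\end{proof}

\begin{corollary}
Let $Y$ be normal with $K_Y$ $\Q$-Cartier.
\begin{enumerate}
\item[(a)] There is a projective birational morphism $X\to Y$, with $X$ klt, to which every star product on $Y$ given by bidifferential operators lifts.
\item[(b)] If $Y$ is affine and $\O(Y)$ is a simple module over its ring of differential operators, then $Y$ is klt.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\pi\colon(X,\Delta)\to Y$ be a dlt model. In (a), the bidifferential operators lift by Theorem \ref{th:operators}, and associativity can be checked on a dense open set. In (b), logarithmic operators preserve $\O_X(-\Delta)$, so the non-zero ideal $\pi_*\O_X(-\Delta)$ is a submodule. Hence $\Delta=0$. Then $\pi$ has no exceptional divisors, so $K_X=\pi^*K_Y$ and $Y$ is klt.
\end{proof}

For cones, part (b) goes back to the example of Bernstein--Gelfand--Gelfand \cite{bgg} and to Mallory \cite{mal}.

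\begin{remark}
Theorem \ref{th:operators} can be phrased in the language of \cite{lm}. The ideals
\[ \O_{Y,(i)}=\{f\mid \ord_Ef\ge-i\,A_{Y,0}(E)\ \text{ for all components $E$ of $\Delta$}\}\]
form a multiplicative filtration of $\O_Y$, which plays the role of a weighting with a singular center. Every multidifferential operator has filtration degree $0$ for this filtration. It therefore extends to the deformation space, that is, to the spectrum of the Rees algebra.
\end{remark}

\section{Proof of Theorem \ref{th:estimate}}\label{sec:proof}
We argue by induction on $p$. The idea is that a pole of too high an order would produce a big line bundle of logarithmic forms on a fiber of some exceptional divisor. This is excluded by the Bogomolov--Sommese theorem \cite[Corollary 6.9]{ev}: \emph{if $G$ is a projective manifold, $F_G$ a simple normal crossings divisor, and $\mathcal L\to\Omega^q_G(\log F_G)$ a non-zero map from a line bundle, then $\kappa(\mathcal L)\le q$.}

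\subsection{The divisor of a polyvector field}
The statement is local on $Y$, so we assume that $Y$ is affine, and that $\sigma\ne0$. Choose a projective resolution $\mu\colon W\to X$ on which the divisor in question appears, and put $\varpi=\pi\circ\mu$. Let $F$ be the sum of the $\varpi$-exceptional divisors and the strict transform of $D$. We may assume that $F$ has simple normal crossings. Then
\[ K_W+F=\mu^*(K_X+\Delta)+\sum_{E\subset F}A(E)E.\]

Let $Z$ be the divisor of $\sigma$, regarded as a rational section of $\wedge^pT_W(-\log F)$. Its coefficient along a component $E$ of $F$ is $\deg_E\sigma$. By construction, $\sigma$ defines a morphism
\begin{equation}\label{eq:morphism}
\O_W(Z)\to\wedge^pT_W(-\log F)
\end{equation}
that does not vanish along any prime divisor. Put
\[ L=K_W+F+Z,\qquad N=Z+\sum_{E\subset F}A(E)E,\]
so that
\begin{equation}\label{eq:L}
L=\mu^*(K_X+\Delta)+N.
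\end{equation}
The hypothesis on $\sigma$ implies that $N$ has non-negative coefficients along all non-exceptional divisors. For a non-exceptional $E$, part (a) is immediate: either $E$ lies in $D$ and $\deg_E\sigma\ge0$, or $A(E)=1$ and $\sigma$ is regular along $E$. So part (a) amounts to the statement that $N$ is effective.

\subsection{The leading term}\label{subsec:leading}
\begin{lemma}\label{lem:leading}
Let $p\ge1$, and let $E$ be a $\varpi$-exceptional divisor with $k=\deg_E\sigma<0$. Suppose that
\[ \deg_E(\iota_{df}\sigma)>k\quad\text{for all }f\in\O(Y).\]
Then $L$ is not big on the general fiber of $E$.
\end{lemma}
\begin{proof}
Put $S=\varpi(E)$ and $F_E=(F-E)|_E$. The general fiber $G$ of $E\to S$ is a projective manifold of dimension $g\ge1$. The divisor $F_G=F_E|_G$ has simple normal crossings, and $(K_W+F)|_G=K_G+F_G$. The bundle $\V=T_W(-\log F)|_E$ fits into an exact sequence
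\[ 0\to\O_E\to\V\to T_E(-\log F_E)\to0,\]
where $\O_E$ is spanned by the Euler vector field $\tau\p_\tau$.

Restrict to a dense smooth open subset of $S$ over which $E$ and all strata of $F_E$ are smooth. There the map $\V\to\varpi^*T_S$ is surjective. Its kernel $\V_0$ is the annihilator of the forms $df$ with $f\in\O(Y)$, and we have an exact sequence
\[ 0\to\O_G\to\V_0|_G\to T_G(-\log F_G)\to0.\]

The restriction of \eqref{eq:morphism} to $E$ is the leading term of $\sigma$. By assumption, it is annihilated by contraction with each $df$. So it takes values in $\wedge^p\V_0$, and it is non-zero on $G$. The exact sequence
\[ 0\to\wedge^{p-1}T_G(-\log F_G)\to\wedge^p\V_0|_G\to\wedge^pT_G(-\log F_G)\to0\]
then gives a non-zero map
\[ \O(Z)|_G\to\wedge^jT_G(-\log F_G)\]
with $j=p$ or $j=p-1$. Tensoring with $\O(K_G+F_G)$, we obtain a non-zero map
\[ \O(L)|_G\to\Omega_G^{g-j}(\log F_G).\]
If $j\ge1$, the Bogomolov--Sommese theorem gives $\kappa(L|_G)\le g-1$, as required.

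It remains to exclude the case that only $j=0$ is available. Then $p=1$, and the leading term of the vector field $\sigma$ is a multiple of the Euler vector field. That is, at the generic point of $E$,
\[ \sigma=\tau^k\big(u\,\tau\p_\tau+\tau\xi\big),\]
with $u$ a unit and $\xi$ logarithmic. For a function $f$ with $\ord_Ef=d>0$, it follows that
\begin{equation}\label{eq:euler}
\sigma(f)=d\,u\,\tau^kf+(\text{terms of order}>d+k).
\end{equation}

Since $g\ge1$, the field $\C(E)$ is transcendental over $\C(S)$. Hence there are non-zero $f_1,f_2\in\O(Y)$, of the same order $d$ along $E$, such that $(f_1/f_2)|_E$ is transcendental over $\C(S)$. Choose them with $d$ minimal. Then $d>0$, because functions in $\O(Y)$ restrict on $E$ to elements of $\C(S)$. By \eqref{eq:euler}, the functions $\sigma(f_1),\sigma(f_2)\in\O(Y)$ both have order $d+k<d$, and their quotient has the same restriction to $E$ as $f_1/f_2$. This contradicts the minimality of $d$.
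\end{proof}

\subsection{The induction}
For $p=0$, the field $\sigma$ is a regular function. Then $\deg_E\sigma\ge0\ge-A(E)$, since $(X,\Delta)$ is log canonical. Let $p\ge1$, and assume the theorem for $(p-1)$-vector fields. For $f\in\O(Y)$, the contraction $\iota_{df}\sigma$ is a $(p-1)$-vector field on $Y$ that is logarithmic along $D$. So the induction hypothesis applies to it.

To prove (a), suppose that $N$ is not effective. By Lemma \ref{lem:negativity}, there is an exceptional divisor $E$ with
\[ k=\deg_E\sigma<-A(E)\le0\]
such that $N$ is big on the general fiber $G$ of $E$. Since $K_X+\Delta$ is $\pi$-nef, \eqref{eq:L} shows that $L|_G$ is big. On the other hand, by induction
\[ \deg_E(\iota_{df}\sigma)\ge-A(E)>k\]
for all $f\in\O(Y)$. This contradicts Lemma \ref{lem:leading}. Hence $N$ is effective.

To prove (b), let $E\subset W$ be the strict transform of a $\pi$-exceptional prime divisor of $X$. If this divisor lies in $\Delta$, then $A(E)=0$ and (a) applies. Otherwise $A(E)=1$, and by (a) we only have to exclude $\deg_E\sigma=-1$. In that case $E$ does not occur in the effective divisor $N$, so $N|_G$ is effective on the general fiber $G$. Since $\mu$ maps $E$ birationally onto its image and $K_X+\Delta$ is $\pi$-ample, $\mu^*(K_X+\Delta)$ is big on $G$. By \eqref{eq:L}, $L|_G$ is big. But $\deg_E(\iota_{df}\sigma)\ge0>-1$ for all $f\in\O(Y)$, by part (b) for $p-1$. This again contradicts Lemma \ref{lem:leading}, and Theorem \ref{th:estimate} is proved. \qed

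\end{document}
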